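\documentclass[12pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fj}{\mathfrak j}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Wb}{W_1^{\mathrm b}}
\newcommand{\tv}[1]{\lVert#1\rVert_{TV}}
\newcommand{\inn}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
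\DeclareMathOperator{\stab}{stab}

\title{A Short Proof of the Structure Theorem\\ for Almost Stationary Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gekhtman, Machado, Solan and Yifrach proved an effective Nevo--Zimmer theorem for simple Lie groups of higher rank: an $\eps$-almost stationary measure is almost invariant, unless it gives definite mass to points whose stabilisers lie near parabolic subgroups.

We give a short, self-contained proof. It improves the logarithmic bounds of the original to powers of $\eps$, and it allows step measures other than the heat kernel. The main step is a quantitative Mautner phenomenon obtained from a single correlation estimate.
\end{abstract}

\section{Introduction}

A non-amenable group $G$ acting on a compact space may preserve no probability measure. For each probability measure $\mu$ on $G$, however, there is a \emph{stationary} one, meaning a solution of $\mu*\nu=\nu$. In higher rank, stationary measures can fail to be invariant in only one way.

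\begin{theorem}[Nevo--Zimmer \cite{NZ}]\label{thm:NZ}
Let $G$ be a connected simple Lie group with finite centre and real rank at least two, and let $\mu$ be admissible. A $\mu$-stationary probability measure which is not $G$-invariant has a factor $G/Q$, with $Q$ a proper parabolic subgroup.
\end{theorem}

In applications such as \cite{FG}, the stationary measure arises as a limit of the averages $\frac1n\sum_{i<n}\mu^{*i}*\delta_x$. Each average already solves $\mu*\nu=\nu$ up to an error $2/n$. Gekhtman, Machado, Solan and Yifrach \cite{GMSY} proved a version of Theorem~\ref{thm:NZ} for such approximate solutions, and used it in \cite{GMSY2} to obtain rates for the growth of the injectivity radius and for Benjamini--Schramm convergence.

This paper gives a much shorter proof of their theorem. The proof also yields a stronger statement:
\begin{quote}
up to a power of $\eps$, the non-invariance of an $\eps$-almost stationary measure is at most a constant times the mass of the points whose stabilisers, on a polynomially large ball, are polynomially close to a parabolic subgroup.
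\end{quote}

\subsection{Context}

To our knowledge, \cite{GMSY} contains the only earlier proof. We keep its outline, which is that of Nevo and Zimmer \cite{NZ99,NZ}. One passes to a measure invariant under a solvable subgroup, following Furstenberg \cite{Fur}, and then averages along a singular direction, an idea going back to Margulis \cite{Mar}. From \cite{GMSY} we also take the idea of propagating almost invariance along words in a stabiliser and a horospherical subgroup, and the use of the {\L}ojasiewicz inequality and the Borel--Tits theorem to find the parabolic subgroup. No result of \cite{GMSY,GMSY2,NZ99,NZ} is used.

A polynomial rate is proposed as a conjectural target in \cite[Remark~1.3]{GMSY}. Theorem~\ref{thm:poly} below attains it.

\subsection{Almost stationary measures and almost factors}

The following notions are those of \cite{GMSY}. From now on $G$ is as in Theorem~\ref{thm:NZ}, $D=\dim G$, and $K$ is a maximal compact subgroup with Haar probability measure $m_K$. Let $d_G$ be a left-invariant Riemannian metric, $G_r$ its closed ball of radius $r$ about $e$, and $G_R^{\|}$ the ball of radius $R$ for a fixed matrix norm. All we need about the latter is that $G_R^{\|}\subset G_{C\log R}$ for $R\geq2$. The compact space of maximal proper parabolic subgroups is denoted by $\Qq$.

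A \emph{$G$-space} is a metric space $X$ on which $G$ acts continuously. It has \emph{locally Lipschitz orbits} if each map $g\mapsto gx$ is $1$-Lipschitz on $G_1$. For Borel probability measures, $\tv{\nu_1-\nu_2}$ is the supremum of $|\nu_1(\varphi)-\nu_2(\varphi)|$ over measurable $\varphi$ with $|\varphi|\leq1$. Restricting to $1$-Lipschitz $\varphi$ defines $\Wb(\nu_1,\nu_2)$.

\begin{definition}
A probability measure $\nu$ on $X$ is \emph{$\eps$-almost stationary} if $\tv{\mu*\nu-\nu}\leq\eps$. Given $f:X\to\RR$, it is \emph{$(f,\delta)$-almost invariant} if $\Wb(f_*(g\nu),f_*\nu)\leq\delta$ for all $g\in G_1$.
\end{definition}

\begin{definition}
An \emph{$(R,\delta)$-projective factor} on a measurable set $W\subset X$ is a measurable map $\pi:W\to\Qq$ such that $d_G(\gamma,\pi(x))\leq\delta$ for all $x\in W$ and $\gamma\in\stab_G(x)\cap G_R^{\|}$.
\end{definition}

We assume that the step measure $\mu$ is $K$-bi-invariant, has a bounded continuous density which is positive at $e$, and satisfies $\int d_G(g,e)\,d\mu(g)<\infty$. The time-one heat kernel, used in \cite{GMSY}, has these properties.

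\subsection{The main theorem}

\begin{theorem}[{\cite[Theorem~1.10]{GMSY}}]\label{thm:qnz}
Let $\mu$ be the time-one heat kernel. There are $C,c,c',A_G,\eps_0>0$, depending only on $G$, for which the following holds. Suppose that $X$ is a $G$-space with locally Lipschitz orbits, $0<\eps<\eps_0$, $\nu$ is $\eps$-almost stationary, $f:X\to[-1,1]$ is $1$-Lipschitz, and $\eta\in[0,1]$. Then at least one of these statements is true:
\begin{enumerate}
\item $\nu$ is $\bigl(f,C(|\log\eps|^{-c}+\eta^{1/4})\bigr)$-almost invariant;
\item for each $\zeta>A_G/\log|\log\eps|$, some set of $\nu$-measure at least $\eta$ has an $(R_\zeta,\delta_\zeta)$-projective factor, where
\[
R_\zeta=|\log\eps|^{\zeta/(40D)},\qquad \delta_\zeta=CR_\zeta^{c'}\zeta^c .
\]
\end{enumerate}
\end{theorem}

We deduce it from the following inequality.

\begin{theorem}[Polynomial rates]\label{thm:poly}
There are $C,c_0,\eps_0>0$, depending only on $G$ and $\mu$, for which the following holds. Let $X$ be a $G$-space with locally Lipschitz orbits and let $0<\eps<\eps_0$. Then there is an open set $W\subset X$ with an $(\eps^{-c_0},\eps^{c_0})$-projective factor such that every $\eps$-almost stationary $\nu$ satisfies
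\[
\Wb(g\nu,\nu)\leq C\bigl(\eps^{c_0}+\nu(W)\bigr)\qquad(g\in G_1).
\]
\end{theorem}

\subsection{Methods: smoothing and differentiating}

Let $G=KAN$ be an Iwasawa decomposition. Let $a\in A$ be a singular element, expanding the subgroup $V\leq N$. In the exact case one writes $\nu=m_K*\lambda$ with $\lambda$ invariant under $AN$, and forms the ergodic average $F$ of $f$ along $a$. For typical $x$, the function $g\mapsto F(gx)$ is right invariant under $V$, by the Mautner phenomenon, and under $\stab_G(x)$. If these two groups generate $G$, the function is constant, and this makes $\lambda$ invariant under the centraliser of $a$. In higher rank such centralisers generate $G$. Three steps of this argument need rates.

\paragraph{The decomposition.} The Iwasawa projection of the random walk is a random walk on $AN$. Its almost invariance is derived in \cite{GMSY} from sharp heat-kernel asymptotics. We observe instead that its entropy grows logarithmically. Passing from entropy to almost invariance is the method of Kaimanovich--Vershik \cite{KV} and Derriennic \cite{Der}, in the quantitative form of \cite{EK,BDKY}.

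\paragraph{The Mautner phenomenon.} In \cite{GMSY}, forward and backward averages are compared by pigeonholing over dyadic times. This costs a logarithm, and leaves an exceptional set which words must be perturbed to avoid. We first convolve $F$ with a bump function on $G$, obtaining a Lipschitz function $\phi$. For $v\in V$, the coboundary $\phi\circ v-\phi$ has decaying correlations along $a$; an estimate of this kind appears in Chaika--Eskin \cite[\S3]{CE}. The coboundary is therefore almost orthogonal to all long averages. But $\phi$ is itself a mixture of long averages, and a function almost orthogonal to its own coboundary is almost invariant. Since $\phi$ is smooth along orbits, for most $x$ the estimate holds on an entire large ball in the orbit of $x$, so no word needs to be perturbed.

\paragraph{Generation.} Smoothness also lets us differentiate. We thus only need conjugates of the Lie algebra of $V$ by words of length $D$ to span that of $G$. We never have to fill a ball of $G$ with words in the stabiliser and $V$.

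\subsection{Organisation of the paper}

Section~\ref{sec:nota} contains notation and the classical results we quote. Sections~\ref{sec:dec}, \ref{sec:gen} and~\ref{sec:mautner} treat the decomposition, generation and the Mautner phenomenon. Both theorems are proved in Section~\ref{sec:final}.

\section{Notation and classical facts}\label{sec:nota}

Constants in $O(\cdot)$ and $\ll$ depend only on $G$, with its fixed metric and norm, and on $\mu$. For a function $\phi$ on $X$, we write $\phi\circ g$ for $x\mapsto\phi(gx)$.

\subsection*{Norms and test functions}

Equip $\fg=\operatorname{Lie}(G)$ with the Cartan inner product attached to $K$, and put
\[
\|g\|=\|\Ad g\|_{\mathrm{op}},\qquad \ell(g)=1+\log\|g\|,\qquad B_R=\{g:\|g\|\leq R\}.
\]
This norm is submultiplicative, $K$-bi-invariant and invariant under inversion. Moreover $\ell(g)\asymp1+d_G(g,e)$. For $R\geq2$, the set $B_R$ is compact of volume at most $R^{O(1)}$, and $G_R^{\|}\subset B_{R^{O(1)}}$. If $\ad Y$ is nilpotent, then $\ad Y=\log\Ad e^Y$ is a polynomial in $\Ad e^Y$, so
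\begin{equation}\label{eq:log}
\|Y\|\ll\|e^Y\|^D .
\end{equation}

Let $\Ff$ be the set of continuous $f:X\to[-1,1]$ such that
\[
|f(e^Yx)-f(x)|\leq\|Y\|\qquad(Y\in\fg,\ x\in X).
\]
If $f\in\Ff$, then $\|g\|^{-1}f\circ g\in\Ff$. When orbits are locally Lipschitz, subdividing the path $e^{tY}x$ gives $d_X(e^Yx,x)\ll\|Y\|$. Hence a fixed multiple of $\Ff$ contains all $1$-Lipschitz functions bounded by $1$.

\subsection*{Singular directions}

Write $S=AN$, and let $\fa,\fn$ be the Lie algebras of $A,N$. Given a simple root $\alpha$, let $H_\alpha\in\fa$ be the vector on which $\alpha$ vanishes and all other simple roots equal $1$. \emph{As the rank is at least two, $H_\alpha\neq0$.} Decompose
\[
\fg=\overline\fv\oplus\fl\oplus\fv
\]
into the negative, zero and positive eigenspaces of $\ad H_\alpha$, and put $a=e^{H_\alpha}$. For $t\geq0$, the operators $\Ad(a^t)|_{\overline\fv}$ and $\Ad(a^{-t})|_{\fv}$ have norm at most $e^{-t}$. Let $V=\exp\fv\leq N$ and $\overline V=\exp\overline\fv$. Let $P=Z_G(H_\alpha)V\supset S$ be the proper parabolic subgroup with Lie algebra $\fp=\fl\oplus\fv$. Finally, $\fv_1$ is the closed unit ball of $\fv$ and $V_1=\exp\fv_1$. The root $\alpha$ is arbitrary, and stays fixed until the proof of Theorem~\ref{thm:poly}.

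\subsection*{Quoted results}

Besides basic structure theory, the Iwasawa and Cartan integration formulas \cite[Ch.~I, \S5]{Hel}, and the inequalities of Gibbs and Pinsker, we use three facts.
\begin{itemize}
\item[(A)] If $\Theta$ is a nonzero real-analytic function on the connected group $K$, then $\log|\Theta|$ is integrable. This follows from the Weierstrass preparation theorem.
\item[(B)] (Borel--Tits \cite[Proposition~3.1]{BT}.) If a nonzero subalgebra of $\fg$ consists of $\ad$-nilpotent elements, then its normaliser in $G$ lies in a proper parabolic subgroup.
\item[(C)] ({\L}ojasiewicz; see \cite[Theorem~2.6.6 and Proposition~2.6.2]{BCR}.) Let $\varphi_1,\varphi_2$ be continuous semialgebraic functions on a closed semialgebraic subset of $\RR^n$, and suppose that $\varphi_2$ vanishes wherever $\varphi_1$ does. Then $|\varphi_2(z)|^{k}\leq C(1+\|z\|)^{C}|\varphi_1(z)|$ for some $k,C\geq1$.
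\end{itemize}

\begin{lemma}[The big cell]\label{lem:cell}
Almost every $g\in G$ is uniquely a product $\bar v(g)p(g)$ with $\bar v(g)\in\overline V$ and $p(g)\in P$. For $R\geq2$ we have $\int_{B_R}\ell(\bar v(g))\,dg\leq R^{O(1)}$.
\end{lemma}

\begin{proof}
The big cell $\overline VP\cong\overline V\times P$ is Zariski open, and $\Ad\bar v(g)$ is a rational function of $\Ad g$, regular at $e$. So $\|\bar v(k)\|\ll|\Theta(k)|^{-1}$ on $K$, for an analytic $\Theta$ with $\Theta(e)\neq0$. By (A), $\ell(\bar v(k))$ is integrable on $K$. Since $\bar v(ks)=\bar v(k)$ for $s\in S$, and $KB_R=B_R$, the integral over $B_R$ is a constant times the volume of $B_R$.
\end{proof}

\section{Furstenberg decomposition via entropy}\label{sec:dec}

\begin{proposition}\label{prop:dec}
Let $0<\eps\leq1$ and $\tau=\eps^{1/4}$. If $\nu$ is $\eps$-almost stationary, there is a probability measure $\lambda$ on $X$ such that $\tv{m_K*\lambda-\nu}\ll\tau$ and
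\begin{equation}\label{eq:S}
\tv{s\lambda-\lambda}\ll\tau\,\ell(s)\qquad(s\in S).
\end{equation}
\end{proposition}

\begin{proof}
Let $p_n$ be the density of $\mu_n=\mu^{*n}$. Since $\mu_n$ is left $K$-invariant, there is a unique probability measure $\sigma_n$ on $S$ with $\mu_n=m_K*\sigma_n$. We have $\sigma_{n+1}=\sigma_1*\sigma_n$, because
\[
m_K*\sigma_1*\sigma_n=\mu*\sigma_n=\mu*m_K*\sigma_n=\mu_{n+1}.
\]
Let $\mathbf e\in\bigwedge^{\dim N}\fg$ be a unit vector representing $\fn$, and put $\chi(g)=\|g\mathbf e\|$. In the coordinates $g=ks$, Haar measure is $\chi(s)\,dk\,ds$, where $ds$ is left Haar measure on $S$. So $\sigma_n$ has density $p_n\chi$, and its entropy relative to $ds$ is
\[
\Hh_n=-\int_S\log(p_n\chi)\,d\sigma_n=-\int_G\log p_n\,d\mu_n-\int_G\log\chi\,d\mu_n .
\]
Here $\Hh_n>-\infty$, as $p_n$ is bounded, $|\log\chi|\ll\ell$, and $\int\ell\,d\mu_n\ll n$.

\smallskip
\emph{Step 1: $\Hh_n\leq O(\log2n)$.}
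Write $g\in Ke^{\kappa(g)}K$ with $\kappa(g)$ in the closed positive chamber, and let $2\rho$ be the sum of the positive roots with multiplicity. Haar measure has density $O(e^{2\rho(\kappa)})$ in Cartan coordinates. Hence the function $e^{-2\rho(\kappa)-\|\kappa\|/n}$ has integral $O(n^{\dim A})$ over $G$. Let $q_n$ be its normalisation to a probability density. Gibbs' inequality and $\int\|\kappa\|\,d\mu_n\ll n$ give
\[
-\int\log p_n\,d\mu_n\leq-\int\log q_n\,d\mu_n\leq\int2\rho(\kappa)\,d\mu_n+O(\log2n).
\]
On the other hand, for $H\in\fa$ the action of $e^H$ is symmetric, so
\[
\chi(k'e^Hk)\geq|\inn{e^Hk\mathbf e,\mathbf e}|=e^{2\rho(H)}|\inn{k\mathbf e,\mathbf e}|\qquad(k,k'\in K).
\]
By (A) and the $K$-bi-invariance of $\mu_n$, it follows that $\int\log\chi\,d\mu_n\geq\int2\rho(\kappa)\,d\mu_n-O(1)$. Subtracting proves the claim.

\smallskip
\emph{Step 2: almost invariance.}
Take $n=\lceil\eps^{-3/4}\rceil$. By Step 1, some $1\leq j\leq n$ has $\Hh_{j+1}-\Hh_j\leq O(n^{-2/3})=O(\tau^2)$. Left translation preserves entropy and $\sigma_{j+1}=\int s\sigma_j\,d\sigma_1(s)$. So this increment is an average of Kullback--Leibler divergences, and Pinsker's inequality gives
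\[
\Hh_{j+1}-\Hh_j=\int\mathrm{KL}(s\sigma_j\,\|\,\sigma_{j+1})\,d\sigma_1(s)\geq\frac12\int\tv{s\sigma_j-\sigma_{j+1}}^2\,d\sigma_1(s).
\]
Fix a compact identity neighbourhood $U\subset S$ such that the density of $\sigma_1$ is positive on $U^2$. By Cauchy--Schwarz, $\int_{U^2}\tv{s\sigma_j-\sigma_{j+1}}\,ds\ll\tau$. For $s_0\in U$, average the inequality
\[
\tv{s_0\sigma_{j+1}-\sigma_{j+1}}\leq\tv{\sigma_{j+1}-s\sigma_j}+\tv{s_0s\sigma_j-\sigma_{j+1}}
\]
over $s\in U$ to see that its left side is $O(\tau)$. Thus $\lambda=\sigma_{j+1}*\nu$ satisfies \eqref{eq:S} on $U$. Also
\[
\tv{m_K*\lambda-\nu}=\tv{\mu_{j+1}*\nu-\nu}\leq(n+1)\eps\ll\tau .
\]

It remains to write any $s\in S$ as a product of $O(\ell(s))$ elements of $U$. Let $s=e^He^Y$ with $H\in\fa$ and $Y\in\fn$. Comparing eigenvalues gives $\|e^H\|\leq\|s\|$. Hence $\|H\|\ll\ell(s)$, and $\|Y\|\ll\|s\|^{2D}$ by \eqref{eq:log}. Consequently $s=e^{H+H'}e^{Y'}e^{-H'}$ for some $H'\in\fa$ and $Y'\in\fn$ with $\|H'\|\ll\ell(s)$ and $\|Y'\|\leq1$, which suffices.
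\end{proof}

\section{An infinitesimal generation dichotomy}\label{sec:gen}

We measure closeness to a parabolic subgroup linearly. For $Q\in\Qq$, let $\Pi_Q$ be the orthogonal projection of $\fg$ onto $\fq=\operatorname{Lie}(Q)$. For $g\in G$ and nonempty compact $\Sigma\subset G$, put
\[
\omega(g,Q)=\|(1-\Pi_Q)\Ad(g)\Pi_Q\|_{\mathrm{op}},\qquad
\omega(\Sigma)=\min_{Q\in\Qq}\max_{\gamma\in\Sigma}\omega(\gamma,Q).
\]
Since $Q$ is the normaliser of $\fq$, we have $\omega(g,Q)=0$ exactly when $g\in Q$. For $R\geq2$, define
\[
\Sigma_x=\stab_G(x)\cap B_R,\qquad W_R=\{x\in X:\omega(\Sigma_x)<R^{-3}\}.
\]
We show that $W_R$ has an almost projective factor, and that elsewhere conjugates of $\fv$ span $\fg$ with polynomial control.

\begin{lemma}[The almost factor]\label{lem:factor}
The set $W_R$ is open and $K$-invariant. There is a Borel map $\pi:W_R\to\Qq$ with $d_G(\gamma,\pi(x))\ll R^{-1}$ for all $x\in W_R$ and $\gamma\in\Sigma_x$.
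\end{lemma}

\begin{proof}
Invariance holds because $\Ad K$ is orthogonal. For fixed $Q$, the set of $x$ fixed by no element of the compact set $\{\gamma\in B_R:\omega(\gamma,Q)\geq R^{-3}\}$ is open. As $Q$ runs through a dense sequence in $\Qq$, the union of these open sets is $W_R$. Let $\pi(x)$ be the first $Q$ whose set contains $x$.

Let $Q=\pi(x)$ and $\gamma\in\Sigma_x$. Every unit vector of $\Ad(\gamma)\fq$ lies within $R\,\omega(\gamma,Q)\leq R^{-2}$ of $\fq$. As $G=KQ$, the two subspaces lie on the same $K$-orbit in the Grassmannian. This orbit is one of finitely many compact submanifolds, so $\Ad(\gamma)\fq=\Ad(k)\fq$ for some $k\in K$ with $d_G(k,e)\ll R^{-2}$. Then $k^{-1}\gamma\in Q$, and $d_G(\gamma,k^{-1}\gamma)=d_G(e,\gamma^{-1}k^{-1}\gamma)\ll R^{-1}$.
\end{proof}

\begin{lemma}\label{lem:span}
If a subgroup $\Gamma\leq G$ contains $V$ and lies in no $Q\in\Qq$, then $\Ad(\Gamma)\fv$ spans $\fg$.
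\end{lemma}

\begin{proof}
For the Killing form, the orthogonal complement of $\fv$ is $\fp$. So the complement of $\Ad(\Gamma)\fv$ is the subalgebra $\fj=\bigcap_{\gamma\in\Gamma}\Ad(\gamma)\fp$, and we must show that $\fj=0$.

The space $\fj\cap\fv$ and its $\Gamma$-conjugates are ideals of $\fj$ consisting of $\ad$-nilpotent elements. By Engel's theorem they annihilate each composition factor of the $\fj$-module $\fg$. Their sum is therefore a subalgebra of $\ad$-nilpotent elements normalised by $\Gamma$. It vanishes by (B), so $\fj\cap\fv=0$.

Since $V$ normalises $\fj$, we get $[\fj,\fv]\subset\fj\cap\fv=0$. It now suffices to show that the centraliser of $\fv$ in $\fp$ lies in $\fv$. This centraliser is $\ad H_\alpha$-stable, so it is the sum of its intersections with $\fv$ and with $\fl$. The second intersection is an ideal of $\fl$ which commutes with $\fv$, and hence with its Killing dual $\overline\fv$. It is thus a proper ideal of $\fg$, and is zero.
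\end{proof}

\begin{proposition}[Effective spanning]\label{prop:gen}
If $x\notin W_R$, then every linear form $\xi$ on $\fg$ satisfies
\[
\|\xi\|\leq R^{O(1)}\max\bigl\{|\xi(\Ad(w)Y)|:\ w\in(\Sigma_x\cup V_1)^D,\ Y\in\fv_1\bigr\}.
\]
\end{proposition}

\begin{proof}
Among the bases of the linear span of $\Ad\Sigma_x$ drawn from $\Ad\Sigma_x$, choose one of maximal volume, as in Auerbach's lemma. Call it $\Ad\gamma_1,\dots,\Ad\gamma_m$, where $m\leq D^2$, and put $\Sigma=\{\gamma_1,\dots,\gamma_m\}\subset\Sigma_x$. By Cramer's rule, each element of $\Ad\Sigma_x$ has coordinates in $[-1,1]$. As $\omega(\gamma,Q)$ is a seminorm in $\Ad\gamma$,
\[
\omega(\Sigma)\geq\omega(\Sigma_x)/m\geq R^{-3}/m .
\]
Put
\[
\Xi(\Sigma)=\min_{\|\xi\|=1}\max\bigl\{|\xi(\Ad(w)Y)|:\ w\in(\Sigma\cup V_1)^D,\ Y\in\fv_1\bigr\}.
\]
We regard $\Xi$ and $\omega$ as functions of an arbitrary tuple in $(\Ad G)^m$. The group $\Ad G$ is a component of the algebraic set $\operatorname{Aut}(\fg)\cap\operatorname{SL}(\fg)$, so it is closed and semialgebraic in $\operatorname{End}(\fg)$. The sets $\Ad V_1$ and $\{\Pi_Q\}$ are compact and semialgebraic, the latter being a finite union of $\Ad K$-orbits. Hence both functions are continuous and semialgebraic.

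The spans of $\Ad((\Sigma\cup V_1)^i)\fv$ increase with $i$, and are constant once two consecutive ones agree. So the span for $i=D$ is that of $\Ad(\Gamma)\fv$, where $\Gamma$ is generated by $\Sigma$ and $V$. By Lemma~\ref{lem:span}, $\omega$ vanishes wherever $\Xi$ does. Now (C) shows that our tuple satisfies $\Xi(\Sigma)\geq R^{-O(1)}$.
\end{proof}

\section{A quantitative Mautner phenomenon via correlations}\label{sec:mautner}

Fix $0<\tau\leq1$, a probability measure $\lambda$ satisfying \eqref{eq:S}, and $f\in\Ff$. Inner products and $\|\cdot\|_2$ refer to $L^2(\lambda)$. Put
\[
T=\lceil\tau^{-1/2}\rceil,\qquad F(x)=\frac1T\sum_{t=1}^Tf(a^tx).
\]

\begin{lemma}[Coboundaries are almost orthogonal to averages]\label{lem:corr}
Let $\Lambda\geq1$, and let $\phi:X\to[-1,1]$ be continuous with $|\phi(e^Yx)-\phi(x)|\leq\Lambda\|Y\|$ for all $Y\in\fv$ and $x\in X$. Let $v\in V_1$ and $u=\phi\circ v-\phi$. Then for every $g=\bar vp\in\overline VP$,
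\[
|\inn{u,F\circ g}|\ll\tau^{1/4}M,\qquad\text{where }M=\log\Lambda+\ell(\bar v)+\ell(g).
\]
\end{lemma}

\begin{proof}
Put $b=p^{-1}ap\in aV\subset S$. Since $\ell(p)\leq M$, we have $\ell(b^t)\ll M+T$ for $|t|\leq T$. By \eqref{eq:S},
\begin{equation}\label{eq:b}
\tv{b^t\lambda-\lambda}\ll\tau^{1/2}M\qquad(|t|\leq T).
\end{equation}
For $j\geq0$ we can write $b^{-j}v^{-1}=e^{Y_j}b^{-j}$, with $Y_j\in\fv$ and $\|Y_j\|\leq\|p\|^2e^{-j}$. The function $u$ satisfies the same Lipschitz condition as $\phi$, with constant $O(\Lambda)$. Applying \eqref{eq:S} to $v$, we obtain
\[
|\inn{u\circ b^{-j},u}|=|\inn{u\circ b^{-j}v^{-1}-u\circ b^{-j},\phi}|+O(\tau)\ll\min\{1,\Lambda\|p\|^2e^{-j}\}+\tau .
\]
These minima have sum $O(M)$ over $j\geq0$. Let $\tilde u=\frac1T\sum_{t=1}^Tu\circ b^{-t}$. Expanding the square and using \eqref{eq:b} gives
\[
\|\tilde u\|_2^2\ll M/T+\tau^{1/2}M\ll\tau^{1/2}M .
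\]

Next, $a^tg=(a^t\bar va^{-t})\,pb^t$, so
\[
|f(a^tgx)-f(pb^tx)|\leq\min\{2,e^{-t}\|\log\bar v\|\}.
\]
By \eqref{eq:log}, these bounds also have sum $O(M)$. Using \eqref{eq:b} again,
\[
\inn{u,F\circ g}=\frac1T\sum_{t=1}^T\inn{u,f\circ pb^t}+O(M/T)=\inn{\tilde u,f\circ p}+O(\tau^{1/2}M).
\]
The lemma follows from Cauchy--Schwarz.
\end{proof}

From now on $R$ exceeds a large constant depending on $G$. In particular, $B_R$ contains $G_1$ and all $e^Z$ with $\|Z\|\leq1$. Choose a smooth probability density $\psi$ on $G$, supported in $G_{1/R}$, with $C^2$-norm at most $R^{O(1)}$, and put
\[
\Phi(x)=\int_G\psi(h)F(hx)\,dh .
\]
Then $|\Phi|\leq1$. Since $\Phi(gx)=\int\psi(hg^{-1})F(hx)\,dh$, the function $\Phi$ is smooth along orbits. Writing $ge^{tZ}=e^{t\Ad(g)Z}g$, we get for all $x\in X$, $g\in G$ and $Z\in\fg$
\begin{equation}\label{eq:smooth}
\Bigl|\frac{d^i}{dt^i}\Phi(ge^{tZ}x)\Bigr|\leq R^{O(1)}(\|g\|\,\|Z\|)^i\qquad(i=1,2).
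\end{equation}

\begin{proposition}[Quantitative Mautner phenomenon]\label{prop:mautner}
The continuous function
\[
\theta(x)=\max\bigl\{|\Phi(gvx)-\Phi(gx)|:\ g\in B_{R^{2D+2}},\ v\in V_1\bigr\}
\]
satisfies $\int\theta^{2D+2}\,d\lambda\leq R^{O(1)}\tau^{1/4}$.
\end{proposition}

\begin{proof}
Let $\mathcal B=B_{R^{2D+3}}\times\fv_1$. For $(g,Y)\in\mathcal B$, put $\phi=\Phi\circ g$ and $u_{g,Y}=\phi\circ e^Y-\phi$. By \eqref{eq:smooth}, Lemma~\ref{lem:corr} applies to $\phi$ with $\Lambda=R^{O(1)}$. But $\phi$ is also the average $\int\psi(hg^{-1})\,F\circ h\,dh$, where $h$ ranges over $B_{R^{2D+4}}$. Integrating Lemma~\ref{lem:corr} over $h$ by means of Lemma~\ref{lem:cell} gives $|\inn{u_{g,Y},\phi}|\leq R^{O(1)}\tau^{1/4}$. Therefore
\begin{equation}\label{eq:L2}
\|u_{g,Y}\|_2^2=\bigl(\|\phi\circ e^Y\|_2^2-\|\phi\|_2^2\bigr)-2\inn{u_{g,Y},\phi}\leq R^{O(1)}\tau^{1/4},
\end{equation}
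since the term in parentheses is $O(\tau)$ by \eqref{eq:S}.

Now fix $x$. By \eqref{eq:smooth}, the function $(g,Y)\mapsto u_{g,Y}(x)$ has gradient at most $R^{O(1)}$ on $\mathcal B$. So its modulus is at least $\theta(x)/2$ at all points of $\mathcal B$ within distance $R^{-O(1)}\theta(x)$ of a point realising $\theta(x)$. As $\dim\mathcal B\leq2D$,
\[
\theta(x)^{2D+2}\leq R^{O(1)}\int_{\mathcal B}|u_{g,Y}(x)|^2\,dg\,dY .
\]
Integrate over $x$ and apply \eqref{eq:L2}.
\end{proof}

\section{Almost invariance versus almost projective factors}\label{sec:final}

We keep the notation of Section~\ref{sec:mautner}.

\begin{proposition}[Additional invariance]\label{prop:levi}
For every $Z\in\fl$ with $\|Z\|\leq1$,
\begin{equation}\label{eq:levi}
|\lambda(f\circ e^Z)-\lambda(f)|\ll\lambda(W_R)+R^{-1}+R^{O(1)}\tau^{1/(16D+16)} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the estimate for $\Phi$.}
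Fix $x\notin W_R$ and $g\in B_R$. Let $w\in(\Sigma_x\cup V_1)^D$, $Y\in\fv_1$ and $0<t\leq1$. Then $e^{t\Ad(w)Y}=we^{tY}w^{-1}$ is a word of length $2D+1$ in the symmetric set $\Sigma_x\cup V_1\subset B_R$. Multiply $g$ on the right by its letters, one at a time. Each partial product $g'$ lies in $B_{R^{2D+2}}$. A letter from $\Sigma_x$ leaves $\Phi(g'x)$ unchanged, and a letter from $V_1$ changes it by at most $\theta(x)$. Hence
\[
|\Phi(ge^{t\Ad(w)Y}x)-\Phi(gx)|\leq(2D+1)\theta(x).
\]
Let $\xi$ be the differential of $h\mapsto\Phi(ghx)$ at $h=e$. Taylor's formula and \eqref{eq:smooth} give
\[
|\xi(\Ad(w)Y)|\ll\inf_{0<t\leq1}\bigl(\theta(x)/t+R^{O(1)}t\bigr)\leq R^{O(1)}\theta(x)^{1/2}.
\]
By Proposition~\ref{prop:gen}, $\|\xi\|\leq R^{O(1)}\theta(x)^{1/2}$. Applying this along the path $g=e^{rZ}$, $0\leq r\leq1$, we find
\[
|\Phi(e^Zx)-\Phi(x)|\leq R^{O(1)}\theta(x)^{1/2}\qquad(x\notin W_R).
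\]
On $W_R$ the left side is at most $2$. By H\"older's inequality and Proposition~\ref{prop:mautner}, \eqref{eq:levi} holds with $\Phi$ in place of $f$.

\smallskip
\emph{Step 2: returning to $f$.}
Put $z=e^Z$, which commutes with $a$ and normalises $V$. Every $h\in G_{1/R}$ can be written as $e^Yv$, with $v\in V_1$, $Y\in\overline\fv\oplus\fl$ and $\|Y\|\ll R^{-1}$. For $t\geq0$ the operator $\Ad(a^t)$ does not expand $Y$, so $F(hzx)=F(vzx)+O(R^{-1})$. For $1\leq t\leq T$ we have $a^tvz=zs_t$, where $s_t=a^tz^{-1}vz\in S$ and $\ell(s_t)\ll T$. Thus \eqref{eq:S} gives $\lambda(F\circ vz)=\lambda(f\circ z)+O(T\tau)$. Averaging over $h$,
\[
\lambda(\Phi\circ z)=\lambda(f\circ z)+O(R^{-1}+\tau^{1/2}).
\]
The same holds for $z=e$, and \eqref{eq:levi} follows from Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $\tau=\eps^{1/4}$ and $R=\tau^{-c_1}$. Choose $0<c_1\leq1$ so small that, for every simple root, the last term of \eqref{eq:levi} is at most $R^{-1}$. Put $W=W_R$; this set depends neither on the root nor on $\nu$. If $c_0<c_1/4$ is small enough, and then $\eps_0$ is small enough, $R$ is as large as required and $G^{\|}_{\eps^{-c_0}}\subset B_R$. By Lemma~\ref{lem:factor}, $W$ then has an $(\eps^{-c_0},\eps^{c_0})$-projective factor.

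Given $\nu$, take $\lambda$ from Proposition~\ref{prop:dec}. Since $W$ is $K$-invariant,
\[
\lambda(W)=(m_K*\lambda)(W)\leq\nu(W)+O(\tau).
\]
Put $E(g)=\sup_{f\in\Ff}|\lambda(f\circ g)-\lambda(f)|$. Write $\fl_\alpha$ for the subalgebra $\fl$ attached to the simple root $\alpha$, and let
\[
\Omega=\bigcup_\alpha\{e^Z:Z\in\fl_\alpha,\ \|Z\|\leq1\}.
\]
Proposition~\ref{prop:levi} gives $E\ll\nu(W)+R^{-1}$ on $\Omega$.

The subalgebra $\fl_\alpha$ contains the centraliser of $\fa$ and the root spaces of $\pm\alpha$, so the $\fl_\alpha$ together generate $\fg$. Hence the compact symmetric set $\Omega$ generates $G$. By Baire's theorem some power of $\Omega$ has interior, and so a fixed power contains $G_1K$. Since $E(gh)\leq E(g)+\|g\|E(h)$, the bound $E\ll\nu(W)+R^{-1}$ extends to $G_1K$. For $g\in G_1$ and $f\in\Ff$ we conclude that
\[
|\nu(f\circ g)-\nu(f)|\leq\int_K\bigl(E(gk)+E(k)\bigr)\,dk+O(\tau)\ll\nu(W)+\eps^{c_0}.
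\]
This bounds $\Wb(g\nu,\nu)$, because its test functions lie in a fixed multiple of $\Ff$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qnz}]
Take $c=c'=A_G=1$ and $C\geq1$ large. Decrease $\eps_0$ so that $3\leq|\log\eps|\leq\eps^{-c_0}$, and let $W$ be given by Theorem~\ref{thm:poly}. If $\nu(W)<\eta$, then for $g\in G_1$
\[
\Wb(f_*(g\nu),f_*\nu)\leq\Wb(g\nu,\nu)\leq C(\eps^{c_0}+\eta)\leq C(|\log\eps|^{-1}+\eta^{1/4}),
\]
which is the first alternative.

Suppose that $\nu(W)\geq\eta$, and let $\zeta>1/\log|\log\eps|$. If $R_\zeta\leq\eps^{-c_0}$, then $W$ has an $(R_\zeta,\delta_\zeta)$-projective factor, because $\delta_\zeta\geq\zeta\geq\eps^{c_0}$. Otherwise $R_\zeta>|\log\eps|$, so $\zeta>1$ and $\delta_\zeta\geq CR_\zeta$. Every element of $G^{\|}_{R_\zeta}$ is then within $\delta_\zeta$ of $e$, and any constant map $X\to\Qq$ is an $(R_\zeta,\delta_\zeta)$-projective factor on all of $X$. Thus the second alternative holds.
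\end{proof}

\begin{thebibliography}{99}

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015), 2332--2373.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{BT} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs.~I}, Invent. Math. 12 (1971), 95--104.

\bibitem{CE} J.~Chaika and A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015), 1--23.

\bibitem{Der} Y.~Derriennic, \emph{Entropie, th\'eor\`emes limite et marches al\'eatoires}, in Probability Measures on Groups VIII, Lecture Notes in Math. 1210, Springer, 1986, 241--284.

\bibitem{EK} A.~Erschler and A.~Karlsson, \emph{Homomorphisms to $\RR$ constructed from random walks}, Ann. Inst. Fourier 60 (2010), 2095--2113.

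\bibitem{FG} M.~Fr\k{a}czyk and T.~Gelander, \emph{Infinite volume and infinite injectivity radius}, Ann. of Math. 197 (2023), 389--421.

\bibitem{Fur} H.~Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963), 335--386.

\bibitem{GMSY} I.~Gekhtman, S.~Machado, O.~Solan and Y.~Yifrach, \emph{The structure of almost stationary measures}, arXiv:2608.01466 (2026).

\bibitem{GMSY2} I.~Gekhtman, S.~Machado, O.~Solan and Y.~Yifrach, \emph{Applications of almost stationarity~I: quantitative growth of injectivity radius and the Stuck--Zimmer theorem}, arXiv:2608.01382 (2026).

\bibitem{Hel} S.~Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{Mar} G.~A.~Margulis, \emph{Quotient groups of discrete subgroups and measure theory}, Funct. Anal. Appl. 12 (1978), 295--305.

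\bibitem{NZ99} A.~Nevo and R.~J.~Zimmer, \emph{Homogenous projective factors for actions of semi-simple Lie groups}, Invent. Math. 138 (1999), 229--252.

\bibitem{NZ} A.~Nevo and R.~J.~Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. 156 (2002), 565--594.

\end{thebibliography}

\end{document}
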